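# On the Exact Exponent for Point–Halfspace Incidences When Avoiding a Biclique

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many incidences can $n$ points and $n$ halfspaces in $\mathbb R^d$ have, if no $k$ halfspaces share $k$ points? For constant $k$, Chan and Har-Peled proved an upper bound with exponent $2-2/(\lfloor d/2\rfloor+1)$, and asked whether it is tight.

We show that it is not tight for any $d\ge 8$, and we determine the exponent in infinitely many dimensions. For $d=\binom{r+1}{2}-1$, there are $O(n^{2-2/r+\varepsilon})$ incidences, and $2-2/r$ is optimal. In general, the exponent is $2-\sqrt{2/d}+O(1/d)$. The coordinates are arbitrary real numbers.

The proof also gives faster algorithms. In particular, it improves the exponent for exact Euclidean minimum spanning trees in every dimension $d\ge7$.

## 1. Introduction

**Problem statement.** Given finite sets of points and halfspaces in $\mathbb R^d$, join each point to the halfspaces containing it. We ask for the largest number of edges in this *incidence graph* when it has $n$ vertices on each side and contains no $K_{k,k}$. Let $z(d)$ be the infimum of all $z$ such that this number is $O_k(n^z)$ for every constant $k$.

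**Background.** The theorem of Fox *et al.* [FPSSZ17] on semi-algebraic graphs gives $z(d)\le 2-2/(d+1)$. Using shallow cuttings, Chan and Har-Peled [CH23] bounded the number of incidences between $n$ points and $m$ halfspaces by $O(k(n+m))$ for $d\le3$, and by
$$O\bigl(k^{2/(\lfloor d/2\rfloor+1)}(mn)^{\lfloor d/2\rfloor/(\lfloor d/2\rfloor+1)}+k(n+m)\bigr)\tag{1}$$
for $d>3$. They showed tightness for $d=2,3,5$, and left the other dimensions open. Hunter *et al.* [HMST25] gave an $\Omega(n\log n/\log\log n)$ lower bound for $d=4$.

In higher dimensions, lower bounds come from squaring a linear inequality, which turns a slab into a halfspace in quadratically many dimensions. Erickson [Eri95] used this map for points and lines. Afshani [Afs12] obtained a lower bound for halfspace range reporting with an exponent of order $\sqrt d$, against $\lfloor d/2\rfloor$ in the upper bound.

The same $\lfloor d/2\rfloor$ governs exact proximity algorithms. Agarwal *et al.* [AESW91] compute Euclidean minimum spanning trees (EMST) in $O(n^{2-2/(\lceil d/2\rceil+1)+\varepsilon})$ time. Recently, Cheng *et al.* [CMD26] achieved near-linear time for $d=3$.

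**Our results.** We show that the squaring construction is optimal.

**Theorem 1.1.** *Fix $r\ge2$ and $\varepsilon>0$, and let $d=\binom{r+1}{2}-1$. For $k\le n$, a $K_{k,k}$-free incidence graph of $n$ points and $n$ halfspaces in $\mathbb R^d$ has $O\bigl(k^2(n/k)^{2-2/r+\varepsilon}\bigr)$ edges. For $r+2/\varepsilon<k\le n$, some such graph has $\Omega\bigl(k^2(n/k)^{2-2/r-\varepsilon}\bigr)$ edges.*

The main contribution is the upper bound for $r\ge4$, as the cases $r=2,3$ are in [CH23]. The consequences are as follows (see Table 1).

- We have $z(9)=3/2$, $z(14)=8/5$, $z(20)=5/3$, and so on.
- Since $z$ is nondecreasing, $z(d)=2-\sqrt{2/d}+O(1/d)$ for all $d$. The exponent in (1) is not tight for any $d\ge8$.
- The exponent $2-2/r$ is also tight for balls in dimension $\binom{r+1}{2}-2$. In that dimension, bichromatic closest pairs and the EMST can be computed in $O(n^{2-2/r+\varepsilon})$ randomized time.

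| Dim | Problem | Previous exponent | New exponent | ref |
|---|---|---|---|---|
| $9$ | halfspace incidences | $8/5$ | $3/2$ (tight) | Theorem 1.1 |
| $14$ | halfspace incidences | $7/4$ | $8/5$ (tight) | Theorem 1.1 |
| $8$ | ball incidences | $8/5$ | $3/2$ (tight) | Corollary 6.2 |
| $7,8$ | EMST | $8/5$ | $3/2$ | Corollary 6.5 |
| $d$ | all three | $2-4/d+O(1/d^2)$ | $2-\sqrt{2/d}+O(1/d)$ | |

*Table 1. Exponents of $n$ in the upper bounds, omitting $\varepsilon$.*

**Our techniques.** A graph with too many edges contains a sparse subgraph that expands well. We take a limit of such subgraphs. In a suitable residue field, the inner product of a point and a halfspace then vanishes on incidences, and is positive on almost all other pairs (Section 3). This step handles coordinates of arbitrarily different magnitudes.

A smooth nonnegative function vanishes to second order at its zeros. One therefore expects the points incident to a halfspace to satisfy additional linear equations. We think of these equations as the *tangent space* at the halfspace, and define it dually at a point.

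If the tangent spaces on either side are large, then projections onto them give strongly correlated functions of the two ends of an edge (Section 4). This argument is modeled on Forster's sign-rank bound [For02]. If they are small on both sides, then overlays of low-dimensional envelopes give a cutting with too few cells (Section 5). Each outcome contradicts expansion.

## 2. Expanding pairs

### 2.1. Preliminaries

We use four known results. Point sets may have repeated points.

**Fact 2.1.**

**(I)** [Mat92] *For $2\le\ell\le n$, any $n$ points in $\mathbb R^a$ can be split into classes of size between $\ell$ and $2\ell$, each enclosed in a simplex, so that every hyperplane crosses $O((n/\ell)^{1-1/a})$ simplices. For bounded $n/\ell$, this takes linear time.*

**(II)** [GK15, BB12] *For a finite set in $\mathbb R^a$ and $N=2^j$, there are $j$ nonzero polynomials, with degrees summing to $O(N^{1/a})$, such that each strict sign vector occurs on at most a $1/N$ fraction of the set. Over any real closed field, polynomials with this degree sum have $O(N^{e/a})$ strict sign vectors on an $e$-dimensional variety of bounded degree.*

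**(III)** [Bar98, For02] *If a finitely supported random vector $X\ne0$ in $\mathbb R^D$ lies in each proper subspace with probability less than $1/D$, then after an invertible linear map, $\mathbb E[XX^T/|X|^2]=I/D$.*

**(IV)** (Upper bound theorem [McM70].) *A polyhedron in $\mathbb R^e$ with $m$ facets has $O(m^{\lfloor e/2\rfloor})$ flags, that is, maximal chains of faces.*

We take limits along a fixed nonprincipal ultrafilter, and write ${}^*\mathbb R$ for the hyperreals. An *internal* object is represented by a sequence of ordinary objects, so Fact 2.1 applies to it term by term. Sets, partitions and families are internal unless stated otherwise.

Probabilities are Loeb probabilities [Loe75]. They are real-valued and countably additive, and every measurable event agrees with an internal one up to a null set. The words *finite*, *constant* and *bounded*, and the notation $O(\cdot)$, refer to ordinary real numbers.

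Throughout Sections 2–5, fix $r\ge4$ and $\alpha_0,\beta_0\in(0,1)$ with $\alpha_0+\beta_0>2-2/r$. Choose $\alpha<\alpha_0$ and $\beta<\beta_0$ with $\alpha+\beta>2-2/r$, and put
$$s=\frac{\beta}{1-\alpha},\qquad t=\frac{\alpha}{1-\beta},\qquad \rho=\frac1{\sqrt{st}}.$$
Then
$$s,t>1,\qquad \frac1{s-1}+\frac1{t-1}=\frac{2-\alpha-\beta}{\alpha+\beta-1}<\frac2{r-2}.\tag{2}$$

**Definition 2.2 (Expansion).** Let $\mathcal X,\mathcal Y$ be ultraproducts of finite sets whose sizes tend to infinity, with uniform measures $\mu,\nu$. A random pair $(X,Y)\in\mathcal X\times\mathcal Y$ with law $\pi$ is *expanding* if, for a constant $C$, every rectangle $A\times B$ satisfies
$$\pi(A\times B)\le C\mu(A)^{\alpha_0}\nu(B)^{\beta_0}.$$
A rectangle is *positive* if $\pi(A\times B)>0$. A *piece* of $\pi$ is a probability measure $\sigma\le K\pi$, for a constant $K$.

Every piece is expanding, and conditioning on an event of positive probability gives a piece. When we restrict to a positive rectangle, we discard the rest of $\mathcal X$ and $\mathcal Y$.

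### 2.2. Consequences of expansion

**Lemma 2.3.** *Consider $O(N)$ cells in $\mathcal X$, each of $\mu$-measure $O(1/N)$. Suppose that each $y$ measurably marks $O(N^{1-\theta})$ cells, where $\theta>1/s$. Then the probability that $X$ lies in a cell marked by $Y$ tends to $0$ as $N\to\infty$, uniformly over the markings.*

*Proof.* Let $\nu_i$ be the $\nu$-measure of those $y$ that mark the $i$th cell, so $\sum_i\nu_i=O(N^{1-\theta})$. By expansion and concavity, the probability is $O(N^{-\alpha}\sum_i\nu_i^\beta)=O(N^{1-\alpha-\theta\beta})$. ∎

**Lemma 2.4.** *For any $f:\mathcal X\to{}^*\mathbb R$ and $g:\mathcal Y\to{}^*\mathbb R$, there is a positive rectangle on which either $f\le g$ throughout or $f\ge g$ throughout.*

*Proof.* Sort $\mathcal X$ by $f$, and split it into $N$ equal groups. Let $y$ mark a group if $g(y)$ lies strictly between the extreme values of $f$ on it. At most one group is marked. By Lemma 2.3, for large $N$, some group contains $X$ and is unmarked with positive probability. Pair it with those $y$ above its range, or with those below. ∎

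We write $\mathrm D$ for relative entropy, $\mathrm H$ for entropy, and $\mathrm I$ for mutual information.

**Lemma 2.5.** *The functional*
$$\Phi(\sigma)=\alpha\,\mathrm D(\sigma_X\|\mu)+\beta\,\mathrm D(\sigma_Y\|\nu)-\mathrm D(\sigma\|\pi)$$
*is bounded above on pieces. Consequently, if $W$ is the cell containing $Y$ in a finite partition of $\mathcal Y$, then $\mathrm I(W;X)\le \mathrm H(W)/t+C'$, where $C'$ does not depend on the partition.*

*Proof.* Let $f=(d\sigma_X/d\mu)^\alpha$ and $g=(d\sigma_Y/d\nu)^\beta$. Integrating over level sets and using Markov's inequality,
$$\mathbb E_\pi[fg]\le C\int_0^\infty\min(1,u^{-\alpha_0/\alpha})\,du\int_0^\infty\min(1,v^{-\beta_0/\beta})\,dv=O(1).$$
Jensen's inequality gives $\Phi(\sigma)\le\log\mathbb E_\pi[fg]$. Averaging this over the pieces $\pi(\,\cdot\mid W)$ gives $\alpha\,\mathrm I(W;X)+\beta\,\mathrm H(W)-\mathrm H(W)\le O(1)$. ∎

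The next lemma is a form of the classical relation between hypercontractivity and maximal correlation [AG76]. For vector-valued functions, covariances and variances are summed over coordinates.

**Lemma 2.6.** *For every $\eta>0$, some piece has the following two properties.*

**(I)** *All measurable $F(X),G(Y)$ with values in the unit ball of $\mathbb R^{r^4}$ satisfy*
$$|\mathrm{Cov}(F,G)|\le\rho\sqrt{\mathrm{Var}F\cdot\mathrm{Var}G}+\eta.$$

**(II)** *If measurable events $\{X\in A\}$ and $\{Y\in B\}$ agree almost surely, then their probability is $0$ or $1$.*

*Proof.* For a small $\lambda>0$, choose $\sigma$ with $\Phi(\sigma)$ within $\lambda^3$ of the supremum. If $\psi$ has $\sigma$-mean zero and $|\psi|\le1$, then $(1\pm\lambda\psi)\sigma$ are pieces. Averaging their values of $\Phi$ cancels the linear terms, and leaves
$$\alpha\|\mathbb E[\psi\mid X]\|_2^2+\beta\|\mathbb E[\psi\mid Y]\|_2^2\le\|\psi\|_2^2+O(\lambda).$$
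Apply this on the span of bounded real functions $f(X),g(Y)$ with mean zero, variance one, and correlation $\varrho$. It shows that the matrix
$$\begin{pmatrix}\alpha&\sqrt{\alpha\beta}\,\varrho\\ \sqrt{\alpha\beta}\,\varrho&\beta\end{pmatrix}$$
has largest eigenvalue at most $1+O(\lambda)$. Hence $\varrho^2\le\rho^2+O(\lambda)$. Functions of very small variance satisfy (I) trivially, so (I) holds for real functions when $\lambda$ is small. Summing over coordinates and using Cauchy–Schwarz gives the vector case.

By (I), an event as in (II) has probability $p$ with $p(1-p)\le\eta/(1-\rho)$. For small $\eta$, such events with $p>1/2$ are therefore closed under countable intersections. Condition on one of least probability. This gives (II), and changes the error in (I) by a quantity that tends to $0$ with $\eta$. ∎

## 3. From inequalities to equations

**Definition 3.1 (Systems).** A *system of dimension $D$* is an expanding pair, together with a vector in ${}^*\mathbb R^D$ for each element of $\mathcal X$ and $\mathcal Y$ (denoted by the same letter), such that:

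- **(S1)** $\langle x,y\rangle\ge-1$ for $(\mu\times\nu)$-almost all $(x,y)$;
- **(S2)** $\langle X,Y\rangle\le1$ almost surely;
- **(S3)** $|\langle x,y\rangle|$ is unbounded on every positive rectangle.

**Theorem 3.2.** *There is no system of dimension $D\le\binom{r+1}{2}$.*

The proof occupies Sections 3–5. Suppose that such a system exists, and take one with $D$ minimal. By (S3), $D\ge1$.

**Lemma 3.3.** *Let $\sigma$ be a piece supported on $A\times B$. Let $f,g$ be positive functions such that $|\langle x,y\rangle|/(f(x)g(y))$ is unbounded on every $\sigma$-positive rectangle. Then no matrix $M$ of rank less than $D$ satisfies $|\langle x,y\rangle-M(x,y)|\le f(x)g(y)$ on $A\times B$.*

*Proof.* By Lemma 2.4, restrict $\sigma$ to a rectangle on which $fg\le1$ throughout or $fg\ge1$ throughout. There, $\max(1,fg)$ is a function of $x$ times a function of $y$. Thus $M/(2\max(1,fg))$ has rank less than $D$. It satisfies (S1)–(S3), contradicting minimality. ∎

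Replace $\pi$ by the piece from Lemma 2.6, with $\eta$ small in terms of $D$ and $\rho$. By Lemma 3.3 with $f=g=1$, neither $X$ nor $Y$ lies in a proper subspace with positive probability. Discard the zero vectors, and write $\hat x=x/|x|$. Applying Fact 2.1(III) to $X$, and the inverse transpose to $Y$, we may assume
$$\mathbb E[\hat X\hat X^T]=I/D.\tag{3}$$

Call a hyperreal $\delta\in(0,1]$ *visible* if $\langle\hat x,\hat y\rangle=O(\delta)$ on some positive rectangle. A quantity is *negligible* if its absolute value is smaller than every visible number.

Let $\delta_j$ be the minimum of $\max|\langle\hat x,\hat y\rangle|$ over rectangles of internal probability at least $1/j$. The numbers $\delta_j/j$ are visible, and every visible number exceeds one of them. Hence negligibility is a measurable event. Positive negligible numbers exist by countable saturation.

**Lemma 3.4.**

**(I)** *If $\delta$ is visible, then countably many rectangles, on each of which $\langle\hat x,\hat y\rangle=O(\delta)$, cover $(X,Y)$ almost surely.*

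**(II)** *For every unit vector $v$, almost surely neither $\langle\hat X,v\rangle$ nor $\langle\hat Y,v\rangle$ is negligible.*

**(III)** *If $\delta$ is visible, then so is $\delta^2$.*

*Proof.* (I) Let $E$ be a countable union of such positive rectangles with maximum probability, and let $A\times B$ be one of them. For $y_0\in B$, projecting the vectors of $A$ onto $y_0^\perp$ lowers the rank, with error $O(\delta|x||y|)$. If $\{X\in A\}\setminus E$ had positive probability, then conditioning on it would contradict Lemma 3.3, by the maximality of $E$. So $E$ is almost surely determined by $X$, and likewise by $Y$. Now apply Lemma 2.6(II).

(II) Otherwise, one of these quantities has absolute value at most $\delta$ with positive probability, for some negligible $\delta>0$. On this event, projection onto $v^\perp$ contradicts Lemma 3.3, with $f(x)g(y)=\delta|x||y|$.

(III) Otherwise, for any constant $\varepsilon>0$, there is an infinitesimal visible $\delta$ such that $\delta^{1+\varepsilon}$ is not visible. By (I), there are finite partitions of $\mathcal X$ and $\mathcal Y$ such that, with probability at least $1-\eta$, the cells containing $(X,Y)$ form a positive rectangle on which $\langle\hat x,\hat y\rangle=O(\delta)$. Call such pairs of cells *good*.

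For a good pair $(A,B)$, let $\{z:z^TQ_A^{-1}z\le1\}$ be the ellipsoid of least volume containing $\pm\hat A$, and define $Q_B$ similarly. By John's theorem, shrinking it by $\sqrt D$ puts it inside $\mathrm{conv}(\pm\hat A)$. So the singular values of $Q_A^{1/2}Q_B^{1/2}$ are $O(\delta)$. They are at least $\delta^{1+\varepsilon}$, since otherwise deleting the smallest one contradicts Lemma 3.3. Thus
$$\delta^{2+2\varepsilon}Q_B^{-1}\preceq Q_A\preceq O(\delta^2)Q_B^{-1}.$$

Put $H_A=\log Q_A/(2\log\delta)$, and similarly $H_B$. The matrix logarithm is monotone, and $Q_A,Q_B\preceq DI$. So, up to infinitesimals,
$$H_A,H_B\succeq0,\qquad I\preceq H_A+H_B\preceq(1+\varepsilon)I.$$
Jensen's inequality gives $\hat x^TH_A\hat x\le0$ on $A$, and $\hat y^TH_B\hat y\le0$ on $B$. The latter implies $\operatorname{tr}H_A\ge1$, again up to an infinitesimal.

Let $F(X)=H_A$ and $G(Y)=I-H_B$, where $A\ni X$ and $B\ni Y$, and use the value $0$ on cells that belong to no good pair. Then $\mathbb E|F-G|^2=O(\eta+\varepsilon^2)$. Since $\rho<1$, Lemma 2.6(I) gives $\mathrm{Var}F=O(\eta+\varepsilon^2)$. By (3),
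$$0\ge\mathbb E[\hat X^TF\hat X]\ge\frac{\operatorname{tr}\mathbb EF}{D}-\sqrt{\mathrm{Var}F}\ge\frac1D-O(\sqrt\eta+\varepsilon),$$
a contradiction. ∎

By (III), the hyperreals of absolute value at most $1/\delta$ for some visible $\delta$ form a convex ring $\mathcal O$. Its quotient by the negligible numbers is a real closed field $\mathbb F$. A bar denotes reduction to $\mathbb F$. A subspace is reduced by reducing an orthonormal basis, and every subspace of $\mathbb F^D$ arises in this way. We write $z\succ0$ if $z$ is positive and not negligible.

**Lemma 3.5.** *Let $(\xi_i)$ be an internal family of random variables, each almost surely not negligible. For every $\eta>0$, there is a visible $\delta$ such that $\Pr[|\xi_i|\le\delta]\le\eta$ for all $i$.*

*Proof.* Consider the internal infimum of the $\eta$-quantiles of the $|\xi_i|$. If it were negligible, then one of these quantiles would be negligible too, contrary to the assumption. ∎

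**Lemma 3.6.** *After restricting to a positive rectangle and normalizing all vectors to unit length, the following hold, also in every piece.*

- **(L1)** *No hyperplane of $\mathbb F^D$ contains $\bar X$, or $\bar Y$, with positive probability.*
- **(L2)** *If $Y'$ is an independent copy of $Y$, then $\langle X,Y'\rangle\succ0$ almost surely.*
- **(L3)** *For every visible $\delta$ and every $\eta>0$, finitely many rectangles on which $|\langle x,y\rangle|\le\delta$ have total probability at least $1-\eta$. In particular, $\langle\bar X,\bar Y\rangle=0$ almost surely.*

*Proof.* Before normalizing, we show that $1/(|X||Y|)$ is almost surely negligible. Otherwise, for some visible $\delta$, the event $|X||Y|<1/\delta$ has positive probability inside a rectangle from Lemma 3.4(I). Applying Lemma 2.4 to this piece gives a positive subrectangle with $|x||y|\le1/\delta$ throughout. On it $\langle x,y\rangle=O(1)$, contradicting (S3).

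So the median $\delta^*$ of $1/(|X||Y|)$ is negligible. Lemma 2.4, applied to the piece $\{1/(|X||Y|)<2\delta^*\}$, gives a positive rectangle with $1/(|x||y|)\le2\delta^*$ throughout. Restrict to it and normalize. Now (S1) and (S2) hold with $2\delta^*$ in place of $1$.

Property (L1) is Lemma 3.4(II). By expansion, the product of the marginals of $\pi$ is absolutely continuous with respect to $\mu\times\nu$. Thus $\langle\bar X,\bar Y'\rangle\ge0$ almost surely. Equality has probability zero by (L1) and Lemma 3.5, proving (L2).

If some infinitesimal is visible, then (L3) follows from Lemma 3.4(I) and (III). Otherwise, we may take $\delta$ to be real. Partition the unit sphere into finitely many sets of diameter $\delta/8$. Each resulting positive rectangle contains a pair with inner product at most $2\delta^*$, and a pair with inner product at least $-2\delta^*$. So $|\langle x,y\rangle|\le\delta$ on it. ∎

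From now on we use only expansion and (L1)–(L3). These are symmetric in $X$ and $Y$.

## 4. When the tangent spaces are large

We need a calculation, which is deferred to Appendix A.

**Lemma 4.1.** *Let $D_r=\binom{r+1}2$ and $h=\lceil t\rceil+1\le D_r$. Let $a,c\ge0$ be integers with $a\ge s\max(c,1)$. Then there is a $\kappa\ge0$ such that, for $u=a+1+\kappa$, we have $uh/D_r>c$ and*
$$\Bigl(\frac{uh}{D_r}-c\Bigr)^2>\rho^2\Bigl(a+(1+\kappa)^2-\frac{u^2}{D_r}\Bigr)\,h\Bigl(1-\frac h{D_r}\Bigr).$$

**Lemma 4.2.** *There is no family of subspaces $T_y$ of dimension $\lceil t\rceil+1$ such that $\bar X\perp\bar T_Y$ with positive probability. Symmetrically, there is no family $T_x$ of dimension $\lceil s\rceil+1$ such that $\bar Y\perp\bar T_X$ with positive probability.*

*Proof.* Let $h=\lceil t\rceil+1$, and pass to a piece where $\bar X\perp\bar T_Y$ almost surely.

*Step 1: Choosing the ambient space.* Among all nonzero subspaces $U$, and all integers $h'$ such that $\dim(\bar T_Y\cap\bar U)=h'$ with positive probability, maximize $\gamma=h'/D'$, where $D'=\dim U$. Condition on this event. We have
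$$\gamma\ge h/D_r,\qquad h'\le h,\qquad D'\le D_r.\tag{4}$$
Replace $T_y$ by the span of the $h'$ principal vectors of $U$ closest to it. This span reduces to $\bar T_y\cap\bar U$. Replace each $x$ by its normalized projection onto $U$. By (L1), this is almost surely well defined over $\mathbb F$, and no hyperplane of $\bar U$ contains $\bar X$ with positive probability. By maximality, every fixed subspace $L\subseteq\bar U$ satisfies
$$\dim(\bar T_Y\cap L)\le\gamma\dim L\quad\text{almost surely}.\tag{5}$$

*Step 2: A subspace attached to each point.* Over the algebraic closure of $\mathbb F$, choose an irreducible projective variety $V$ of least dimension $a$ that contains $\bar X$ with positive probability. Condition on this event. By minimality, $V$ equals its conjugate and so is defined over $\mathbb F$, and $\bar X$ almost surely avoids any given proper subvariety. In particular, $\bar X$ is a smooth point.

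Let $S_X\subseteq\bar U$ be the tangent space at $\bar X$ to the cone over $V$. It has dimension $a+1$ and contains $\bar X$. Pass to a piece on which the inner product on $S_X\times\bar T_Y$ has constant rank $c$. We claim that
$$a\ge s\,c_+,\qquad\text{where }c_+=\max(c,1).\tag{6}$$

Every component of $V\cap\bar T_Y^\perp$ through $\bar X$ has dimension at most $a-c$, the dimension of the tangent space of this intersection. It also has dimension at most $a-1$, since $V$ spans $\bar U$. So $\bar X$ lies on a variety $V_Y$ of bounded degree and dimension at most $a-c_+$ that depends only on $Y$, namely the union of all components of at most this dimension.

Choose $a$ ratios of coordinates, with a common denominator, that are algebraically independent on $V$. They map $\mathcal X$ to ${}^*\mathbb R^a$, wherever the denominator is nonzero. Apply Fact 2.1(II) to the image, scale each polynomial so that its largest coefficient is $\pm1$, and reduce to $\mathbb F$. The reduced polynomials are nonzero, so almost surely none vanishes at the image of $\bar X$.

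We obtain $N$ sign classes, each of $\mu$-measure at most $1/N$. Let $y$ mark the $O(N^{1-c_+/a})$ sign vectors occurring on the image of $V_y$. This marking is measurable, by quantifier elimination in $\mathbb F$. The class of $X$ is almost surely marked by $Y$. Lemma 2.3 now gives $c_+/a\le1/s$, which is (6).

*Step 3: Choosing the inner product.* Fix $\eta>0$, and pass to the piece from Lemma 2.6. Write $\Pi_L$ for the orthogonal projection onto $L$, and $\|\cdot\|$ for the Frobenius norm. We seek a positive definite map $g$ on $U$, with $g$ and $g^{-1}$ having entries in $\mathcal O$, such that
$$\|\mathbb E\,\Pi_{gT_Y}-\gamma I\|\le\eta.\tag{7}$$
This is the subspace version of Fact 2.1(III), with control on the size of $g$.

For positive definite $Q$, let $f_y(Q)=\log\det(Q|_{T_y})-\gamma\log\det Q$, where $Q|_{T_y}$ is the restricted quadratic form. Let $Q$ have eigenvalues $e^{w_1}\ge\dots\ge e^{w_{D'}}$. Let $p_J$ be the Plücker coordinates of an orthonormal basis of $T_Y$ in a corresponding orthonormal eigenbasis. By Cauchy–Binet,
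$$\det(Q|_{T_Y})=\sum_{|J|=h'}p_J^2\exp\Bigl(\sum_{i\in J}w_i\Bigr).$$

Call $J$ *early* if $|J\cap\{1,\dots,j\}|\ge\gamma j$ for all $j$. Summation by parts gives $\sum_{i\in J}w_i\ge\gamma\sum_iw_i$ for early $J$. By (5), the projection of $\bar T_Y$ onto the first $j$ coordinates has rank at least $\gamma j$. So the greedy choice of independent coordinates is almost surely an early $J$ with $\bar p_J\ne0$.

Apply Lemma 3.5 to $\max_{J\text{ early}}|p_J|$, over all orthonormal bases. It gives a visible $\delta$ such that, for every $Q$, we have $f_Y(Q)\ge2\log\delta$ except with probability less than $\eta/(4D)$. As $|f_Y(Q)|\le2D\|\log Q\|$ always,
$$\mathbb Ef_Y(Q)+\eta\|\log Q\|\ \ge\ 2\log\delta+\tfrac\eta2\|\log Q\|,$$
where the expectation is internal. The left side vanishes at $Q=I$. So it has a minimizer $Q=g^2$, with $\|\log Q\|\le(4/\eta)\log(1/\delta)$. Thus $g$ and $g^{-1}$ have entries in $\mathcal O$.

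For symmetric $H$, the derivative of $\mathbb Ef_Y(ge^{\lambda H}g)$ at $\lambda=0$ is $\operatorname{tr}\bigl(H(\mathbb E\,\Pi_{gT_Y}-\gamma I)\bigr)$. Along this curve, $\|\log Q\|$ changes by at most $|\lambda|\|H\|$, because it is the Riemannian distance from $I$ in the positive definite cone. Minimality gives (7).

*Step 4: The correlation.* Apply $g$ to $T_Y$, and $g^{-1}$ to $X$ and $S_X$. This preserves the relations $\bar X\in S_X$ and $\bar X\perp\bar T_Y$, as well as the rank $c$. Take $\kappa$ and $u$ from Lemma 4.1. Let $F$ and $G$ be the standard parts of $\Pi_{S_X}+\kappa\Pi_{\bar X}$ and $\Pi_{\bar T_Y}$.

We have $\operatorname{tr}F=u$ and $\operatorname{tr}(FG)\le c$. By (7), it follows that $\mathrm{Cov}(F,G)\le c-\gamma u+O(\eta)$. Centering at multiples of $I$ shows that
$$\mathrm{Var}F\le a+(1+\kappa)^2-u^2/D',\qquad \mathrm{Var}G\le h'(1-\gamma).$$
The numbers $a,c,h',D'$ were fixed before $\eta$. Applying Lemma 2.6(I), letting $\eta\to0$, and using (4), we get
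$$\frac{uh}{D_r}-c\le\rho\sqrt{\Bigl(a+(1+\kappa)^2-\frac{u^2}{D_r}\Bigr)h\Bigl(1-\frac h{D_r}\Bigr)}.$$
This contradicts Lemma 4.1. ∎

## 5. When the tangent spaces are small

Return to the pair from Lemma 3.6. Let $b+1$ be the largest dimension of a family $T_y$ such that $\bar X\perp\bar T_Y$ with positive probability, and condition on this event. By (L3) and Lemma 4.2,
$$0\le b<t.\tag{8}$$
We may assume that $y\in T_y$, by replacing $T_y$ with the span of $y$ and a $b$-dimensional subspace of $T_y\cap y^\perp$.

Restrict to a positive rectangle on which the largest Plücker coordinate of $T_y$ always belongs to the same coordinate subspace $\Lambda$, of dimension $b+1$. Let $P_y$ be the projection onto $T_y^\perp$ along $\Lambda$. These maps have bounded norm, and $P_YX-X$ is almost surely negligible. For all $z,y,y'$,
$$P_yz-P_{y'}z\in\Lambda,\qquad\langle P_yz,y\rangle=0.\tag{9}$$

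### 5.1. Rounding the points

We first replace $X$ by one of finitely many vectors, in a way that $Y$ can rarely detect.

**Lemma 5.1.** *For every $\eta>0$, there is a bounded vector-valued function $Z$ on $\mathcal X$, with finitely many values, having the following property. If $v\in\Lambda^\perp$ is a bounded random vector, conditionally independent of $X$ given $Y$, then $\langle v,X\rangle$ and $\langle v,Z(X)\rangle$ have the same sign in $\mathbb F$ with probability at least $1-\eta$.*

*Proof.* If $v$ is negligible, both signs are zero. So it suffices to bound the failure probability by $O(\eta)$, uniformly over families of unit vectors $v_y\in\Lambda^\perp$.

The space $\bar T_y+\mathbb F\bar v_y$ has dimension $b+2$. By the maximality of $b$, the product $\langle v_Y,X\rangle$ is almost surely not negligible. Lemma 3.5 gives a visible $\delta<1/2$, independent of the family, such that $|\langle v_Y,X\rangle|>2\delta$ with probability at least $1-\eta$.

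Let $a=\lceil s\rceil-1$, so that $1\le a<s$. By Lemmas 4.2 and 3.5, there is a visible $\delta'$ such that $\Pr[|\Pi_{T_X}Y|\le\delta']\le\eta$ for every family $T_x$ of dimension $a+2$. By (L3), there is a finite partition of $\mathcal X$ such that, with probability at least $1-\eta$, all $x$ in the cell of $X$ satisfy $|\langle x,Y\rangle|\le\delta\delta'/D$.

Suppose that the least-volume ellipsoid around $\pm A$, for a cell $A$, has $a+2$ semi-axes longer than $\delta$. For $x\in A$, let $T_x$ be their span. By John's theorem, the preceding event then implies $|\Pi_{T_X}Y|\le\delta'$. So such cells have total probability at most $2\eta$, and we set $Z=0$ on them.

Every other cell is within distance $\delta$ of an $(a+1)$-dimensional subspace. Project the cell onto this subspace, and then radially onto the boundary of a cube $[-1,1]^{a+1}$ in it. On each facet of each cube, apply Fact 2.1(I) with classes of size about $|\mathcal X|/N$. A facet with fewer points forms one class. We get $O(N)$ classes of measure $O(1/N)$, and any linear function takes both signs on $O(N^{1-1/a})$ of them. By Lemma 2.3, for large $N$, the function $\langle v_Y,\cdot\rangle$ takes both signs on the class of $X$ with probability at most $\eta$.

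Let $Z(x)$ be the centroid of the convex hull of the class of $x$. A nonnegative affine function on a convex body of dimension at most $a$ is, at the centroid, at least $1/(a+1)$ of its maximum. Outside the exceptional events, $\langle v_Y,Z(X)\rangle$ therefore has the sign of $\langle v_Y,X\rangle$, and has absolute value at least $\delta/(a+1)$. ∎

### 5.2. Overlaying envelopes

An *envelope* is the minimum of $m$ affine functions. The following combines the upper bound theorem with Clarkson's sampling argument [Cla87].

**Lemma 5.2.** *For every finitely supported distribution of envelopes on a $b$-dimensional cube, there is a triangulation of the cube into $m^{b+o(1)}$ simplices, such that on each simplex a random envelope is affine with probability $1-o(1)$. Here $m\to\infty$, and the estimates do not depend on the distribution.*

*Proof.* The case $b=0$ is trivial. Draw $j=\lceil\log^2m\rceil$ envelopes, and overlay their subdivisions of the cube.

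Consider a flag $F_0\subset\dots\subset F_b$ of the overlay. For each $i<b$, choose a subdivision in which the smallest faces containing $F_i$ and $F_{i+1}$ differ. In the overlay of these at most $b$ subdivisions, the smallest faces $G_i\supseteq F_i$ are distinct, so they form a flag. It determines the original flag: $F_0=G_0$, and $F_{i+1}$ is the unique $(i+1)$-face inside $G_{i+1}$ that contains $F_i$.

The overlay of $b$ envelopes $\phi_1,\dots,\phi_b$ is a projection of faces of the polyhedron $\{(p,z):p\in\text{cube},\ z_i\le\phi_i(p)\}\subseteq\mathbb R^{2b}$. By Fact 2.1(IV), it has $O(m^b)$ flags. Hence the full overlay has $O(j^bm^b)$ flags, and its bottom-vertex triangulation has at most that many simplices.

Each vertex is determined by at most $b$ of the sampled envelopes. So there are $(jm)^{O(1)}$ candidate simplices, each determined by $O(1)$ of them. Suppose that a random envelope fails to be affine on a candidate with probability more than $1/\sqrt{\log m}$. Then all the other sampled envelopes are affine on it with probability $\exp(-\Omega(\log^{3/2}m))$. A union bound finishes the proof. ∎

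*Proof of Theorem 3.2.* Let $m$ be a large constant, let $\eta=m^{-2}$, and take $Z$ from Lemma 5.1. Choose a finite partition of $\mathcal Y$ such that, within a cell, the laws of $Z(X)$ given $Y=y$ differ by at most $\eta$ in total variation.

We show that any finite refinement $W$ of this partition has a further finite refinement $W^+$ with
$$\mathrm H(W^+\mid W)\le(b+o(1))\log m,\qquad \mathrm I(W^+;X\mid W)\ge(1-o(1))\log m.\tag{10}$$
The estimates will not depend on $W$. For a fixed large $m$, iterating (10) many times then contradicts Lemma 2.5, because $b<t$ by (8).

*The refinement.* Let $p(y)$ be the orthogonal projection of $y$ onto $\Lambda$, rescaled to lie on the boundary of the cube $[-1,1]^{b+1}$. Given $W$, draw $(X_i,Y_i)$, for $i=1,\dots,m$, and $Y'$ independently from the conditional law of the pair. Consider the envelope
$$\phi_z(p)=\min_{i\le m}\langle P_{Y_i}z-z,\ p\rangle,$$
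where $z$ is drawn independently from the law of $Z(X)$ given $W$. For each cell of $W$ of positive probability, apply Lemma 5.2 to this distribution on each facet of the cube. Let $\nabla(y)$ be a simplex containing $p(y)$, and let $W^+=(W,\nabla(Y))$. The first bound in (10) follows.

For a simplex $\nabla$, let $R(\nabla)$ be the event that some vertex $w$ of $\nabla$ satisfies
$$\langle P_{Y_i}X-X,\ w\rangle\succ0\quad\text{for all }i.$$
Write $Z=Z(X)$. Let $R^*(\nabla)$ be the event that some vertex $w$ satisfies
$$\langle P_{Y_i}Z-P_YZ,\ w\rangle\succ0\quad\text{for all }i.$$
Apply Lemma 5.1 to the vectors $(P_{Y_i}-P_Y)^Tw\in\Lambda^\perp$, and recall that $P_YX-X$ is negligible. For both $\nabla=\nabla(Y)$ and $\nabla=\nabla(Y')$, the events $R(\nabla)$ and $R^*(\nabla)$ differ with probability $O(m\eta)=O(1/m)$.

*The event $R(\nabla(Y))$ is likely.* By (L2), we have $\langle P_{Y_i}X_i,Y\rangle\succ0$ almost surely. Apply Lemma 5.1 to the pair $(X_i,Y_i)$ and the vector $P_{Y_i}^TY$. It gives $\langle P_{Y_i}Z(X_i),Y\rangle\succ0$ with probability at least $1-\eta$. By the choice of the initial partition, replacing $Z(X_i)$ with $Z$ changes this probability by at most $\eta$. By (9), with probability $1-O(1/m)$,
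$$\langle P_{Y_i}Z-P_YZ,\ p(Y)\rangle\succ0\quad\text{for all }i.$$
That is, the function $\phi_Z(p)-\langle P_YZ-Z,p\rangle$ is $\succ0$ at $p(Y)$. Given $W$, the vector $Z$ is within $\eta$ of being independent of $Y$. So this function is affine on $\nabla(Y)$ with probability $1-o(1)$, in which case it is $\succ0$ at a vertex. Hence $\Pr[R(\nabla(Y))]=1-o(1)$.

*The event $R(\nabla(Y'))$ is unlikely.* At a cost of $\eta$, take $Z$ to be independent of $Y$ given $W$. The event $R^*(\nabla(Y'))$ implies that, at one of $b+1$ vertices $w$, the function $y\mapsto\langle P_yZ,w\rangle$ is smaller at $Y$ than at each of $Y_1,\dots,Y_m$. By symmetry, this has probability at most $(b+1)/(m+1)$. Hence $\Pr[R(\nabla(Y'))]=O(1/m)$.

Finally, $\mathrm I(W^+;X\mid W)$ is the relative entropy of the law of $(W,X,Y_1,\dots,Y_m,\nabla(Y))$ with respect to that of $(W,X,Y_1,\dots,Y_m,\nabla(Y'))$. The event $R$ depends only on this tuple. It has probability $1-o(1)$ under the first law, and $O(1/m)$ under the second. The data processing inequality gives the second bound in (10). ∎

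## 6. Back to halfspaces and balls

In this section, $r\ge4$ and $d=\binom{r+1}2-1$.

**Lemma 6.1.** *Consider a sequence of point–halfspace incidence graphs in $\mathbb R^d$, in which the sizes of both sides tend to infinity and the density tends to zero. No distribution on their edges is expanding with exponents $\alpha_0,\beta_0\in(0,1)$ such that $\alpha_0+\beta_0>2-2/r$.*

*Proof.* We may assume the halfspaces are closed. Use homogeneous coordinates in $\mathbb R^{d+1}$, so that incidence means $\langle x,y\rangle\le0$. In the $i$th graph, scale the vectors so that all positive inner products exceed $i$. Then (S2) holds, and (S1) holds because the density tends to zero. By expansion, a positive rectangle has positive $(\mu\times\nu)$-measure, so it contains a non-incident pair. This gives (S3), contradicting Theorem 3.2. ∎

### 6.1. Incidences

For a small $\varepsilon>0$ and a parameter $L$, define
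$$\varphi(u,v)=\Bigl(1-\frac1r+\frac\varepsilon4\Bigr)(u+v)+\Bigl(\frac1r-\frac\varepsilon2\Bigr)\sqrt{L^2+(u-v)^2}.$$
Its second derivatives are $O(1/L)$. Its gradient lies in the compact segment
$$\Gamma=\{(\alpha_0,\beta_0):\ \alpha_0+\beta_0=2-2/r+\varepsilon/2,\ \ \alpha_0,\beta_0\le1-\varepsilon/4\}.$$
Also,
$$\varphi(u,v)\ge(1-\varepsilon/4)\max(u,v)+(1-2/r+3\varepsilon/4)\min(u,v).\tag{11}$$

*Proof of Theorem 1.1.* The lower bound is in Appendix B. Suppose that the upper bound fails. Then there is a sequence of $K_{k,k}$-free graphs with more than $k^2N^{2-2/r+\varepsilon}$ edges, where $N=n/k\to\infty$. Let $L=\sqrt{\log N}$.

In each graph, choose nonempty sets $\mathcal X,\mathcal Y$ of points and halfspaces maximizing $E\cdot e^{-\varphi(u,v)}$. Here $E$ is the number of edges between them, $u=\log(|\mathcal X|/k)$, and $v=\log(|\mathcal Y|/k)$. Comparing with the whole graph gives
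$$k^2e^{u+v}\ge E\ge k^2N^{\varepsilon/2-o(1)}e^{\varphi(u,v)}.$$
Since $\max(u,v)\le\log N$, inequality (11) forces $\min(u,v)\to\infty$. By (1), the density of the chosen subgraph tends to zero.

Let $(\alpha_0,\beta_0)\in\Gamma$ be the limit of the gradients of $\varphi$ at $(u,v)$, and let $\pi$ be uniform on the edges of the subgraph. By maximality, and since $L\to\infty$, in the limit $\pi(A\times B)\le\mu(A)^{\alpha_0}\nu(B)^{\beta_0}$ whenever $A$ and $B$ have positive measure. Null sets are handled by enlarging them. This contradicts Lemma 6.1. ∎

**Corollary 6.2.** *Both bounds of Theorem 1.1 hold for points and balls in $\mathbb R^{d-1}$.*

*Proof.* The upper bound follows by lifting to the paraboloid. The points in Appendix B lie on a sphere in $\mathbb R^d$. Project stereographically from one more random point of the same construction, and discard the $o(1)$ fraction of halfspaces containing it. The remaining halfspaces become balls. ∎

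### 6.2. Algorithms

**Lemma 6.3.** *For every $\zeta>0$ there is an $\omega>0$ with the following property. Take $(\alpha_0,\beta_0)\in\Gamma$, and a point–halfspace incidence graph in $\mathbb R^d$ with density at most $\omega$ and at least $1/\omega$ vertices on each side. Then there are weights $w_{A,B}\ge0$ on rectangles, covering each edge with total weight at least $1$, such that*
$$\sum w_{A,B}\,\mu(A)^{\alpha_0}\nu(B)^{\beta_0}\le\zeta.$$

*Proof.* If no such weights exist, linear programming duality gives a distribution $\pi$ on the edges with $\pi(A\times B)\le\zeta^{-1}\mu(A)^{\alpha_0}\nu(B)^{\beta_0}$. Counterexamples with $\omega\to0$ would contradict Lemma 6.1. ∎

**Theorem 6.4.** *Given $n$ points and $n$ halfspaces in $\mathbb R^d$, one can decide with high probability whether there is an incidence, in $O(n^{2-2/r+\varepsilon})$ expected time on the real RAM.*

*Proof.* Treat upper and lower halfspaces separately, and assume general position by symbolic perturbation. Choose a small constant $\zeta$, then a large constant $R$, and then a constant $L\gg\log^2R$. Give a subproblem with $n'$ points and $m'$ halfspaces the potential $\Psi=e^{\varphi(\log n',\log m')}$. If $n'$ or $m'$ is at most $2R$, solve it directly in linear time.

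Otherwise, use Fact 2.1(I) to split both the points and the dual points of the halfspaces into $\Theta(R)$ classes. If, for some pair of classes, all pairs of vertices of their simplices are incident, report an incidence. If this never happens, then each pair of classes with an incident pair of vertices has a simplex crossed by the hyperplane dual to a vertex of the other. There are $O(R^{2-1/d})$ such pairs.

Let $G_{ij}$ join two classes when the $i$th vertex of the first is incident to the $j$th vertex of the second. These $(d+1)^2$ graphs are incidence graphs of density $O(R^{-1/d})$. By convexity, each input incidence lies within an edge of one of them.

Apply Lemma 6.3 to each $G_{ij}$, using the gradient of $\varphi$ at the current sizes. We may round the gradient to within $1/\log R$, so the weights come from a table of constant size. Recurse on each rectangle independently with probability $\min(1,2w_{A,B})$.

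A child has potential $O(\mu(A)^{\alpha_0}\nu(B)^{\beta_0}\Psi)$, with an absolute implied constant. So the children have expected total potential at most $\Psi/2$. By (11), the linear work at a node is $O(n^{\varepsilon/4}\Psi)$. The expected time is therefore $O(n^{2-2/r+3\varepsilon/4})$.

Fix an incident pair. If each child containing it fails to report an incidence with probability at most $1/2$, then the parent fails with probability at most $\max(1/2,e^{-1})$. The recursion is almost surely finite, so induction on a depth cutoff bounds the failure probability by $1/2$. Repeat $O(\log n)$ times. ∎

Deciding whether a red point and a blue point of $\mathbb R^{d-1}$ are within a given distance lifts to the problem above. Chan's optimization technique [Cha99] and the reduction of Agarwal *et al.* [AESW91] then give the following.

**Corollary 6.5.** *For $n$ points in dimension $\binom{r+1}{2}-2$, a bichromatic closest pair and a Euclidean minimum spanning tree can be computed, with high probability, in $O(n^{2-2/r+\varepsilon})$ expected time.*

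## 7. Final remarks

The proof uses compactness, and it gives no explicit bounds on the constants hidden in our upper bounds. It also does not determine $z(d)$ between the special dimensions. For $\binom{r+1}2-1<d<\binom{r+2}2-1$, it gives only $2-2/r\le z(d)\le2-2/(r+1)$.

**Problem 7.1.** Determine $z(d)$ in the remaining dimensions. In particular, what is the largest $d$ for which $z(d)=2-2/r$?

It would also be interesting to find tight bounds when the numbers of points and halfspaces are polynomially different.

## A. Proof of Lemma 4.1

Let $\ell=r-2$. By (2), the harmonic mean of $s-1$ and $t-1$ exceeds $\ell$, and hence so do their geometric and arithmetic means. Therefore $\rho<1/(r-1)$ and $(s+1)(t+1)>r^2$.

**The case $c\le1$.** Take $\kappa=1$, so $u=a+2$. The positive integers $p=a-1$ and $q=h-2$ satisfy $1/p+1/q<2/\ell$. Hence $p+q\ge2\ell+1$, $pq>\ell(p+q)/2$, and $q>\ell/2$. Let $M=r(r+1)=2D_r$. Then
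$$\Delta:=uh-M=pq+2(p+q)+q+6-M>h-r/2+1>0.$$
In particular, $g:=uh/D_r>2$. The right side of the desired inequality is
$$\rho^2uh\Bigl(1+\frac2u-\frac gh\Bigr)\Bigl(1-\frac gu\Bigr)\le\rho^2uh\Bigl(1-\frac1h\Bigr)^2,$$
because the last factor on the left is nonnegative, and the two bracketed factors sum to at most $2-2/h$.

It thus suffices to show that $(r-1)(g-1)>\sqrt{uh}\,(1-1/h)$. We have $g-1=(M+2\Delta)/M$ and $\sqrt{uh}\le(r+\frac12)(M+\Delta/2)/M$. Substituting these and rearranging, it suffices that
$$\Delta\bigl((6r-9)h+2r+1\bigr)>M(6h-4r-2).$$
By the lower bound on $\Delta$, the left side minus the right side exceeds
$$(6r-9)h^2-\bigl(9r^2-\tfrac{13}2r+8\bigr)h+4r^3+5r^2+\tfrac72r+1.$$
This quadratic in $h$ has discriminant $-15r^4-93r^3+\frac{1129}4r^2-2r+100$, which is negative for $r\ge4$. So the quadratic is positive.

**The case $c\ge2$.** Take $1+\kappa=a/s\ge c$. Put $A=s+1$ and $g=Ah/D_r$, so that $u=(1+\kappa)A$ and $g>2r/(r+1)$. Then $uh/D_r-c\ge(1+\kappa)(g-1)>0$. After dividing by $(1+\kappa)^2$ and using $1+\kappa\ge2$, it suffices to show that
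$$2(r-1)^2(g-1)^2>\Bigl(A+1-\frac{2A^2}{D_r}\Bigr)h\Bigl(1-\frac h{D_r}\Bigr).\tag{12}$$
The left side exceeds $2(r-1)^4/(r+1)^2$, and the right side is at most $(1+D_r/8)D_r/4$. This settles $r\le8$:

| $r$ | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|
| left side is at least | 6.4 | 14.2 | 25.5 | 40.5 | 59.2 |
| right side is at most | 5.7 | 10.8 | 19.1 | 31.5 | 49.5 |

For $r\ge9$, the right side of (12) is at most $(A+1)h(1-g/A)\le Ah=gD_r$. The left side exceeds $g(r-1)^4/(r(r+1))$, which is at least $gD_r$ in this range. ∎

## B. On the lower bound

We use random thin slabs, following Chazelle and Rosenberg [CR96], together with the squaring map from the introduction.

Let $w=n^{-2/r-\varepsilon}$, with $\varepsilon$ small. Choose independent uniform unit vectors $u_1,\dots,u_n,v_1,\dots,v_n\in\mathbb R^r$. The symmetric $r\times r$ matrices of trace one form an affine space of dimension $d$. In it, take the points $u_iu_i^T$ and the halfspaces $\{Q:v_j^TQv_j\le w^2\}$. The points have Frobenius norm one, so they lie on a sphere.

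An incidence means that $|\langle u_i,v_j\rangle|\le w$. These events are pairwise independent, and each has probability $\Theta(w)$. So there are $\Theta(n^{2-2/r-\varepsilon})$ incidences with probability tending to one.

For any $r$ vectors from each side of a biclique,
$$|\det(u_i)|\cdot|\det(v_j)|=|\det(\langle u_i,v_j\rangle)|\le r!\,w^r.$$
Thus, on one side of the biclique, all $r\times r$ determinants have absolute value at most $\tau=\sqrt{r!\,w^r}=O(n^{-1-\varepsilon r/2})$.

The probability that $k_0$ given random vectors have this property is $O(\tau^{k_0-r})$. Indeed, choose $r$ of them with the largest determinant. By Cramer's rule, the others lie in a centrally symmetric parallelepiped of volume $O(\tau)$ determined by these $r$. It meets the unit sphere in a set of measure $O(\tau)$.

For $k_0=\lfloor r+2/\varepsilon\rfloor+1$, we have $n^{k_0}\tau^{k_0-r}\to0$. So the graph is $K_{k_0,k_0}$-free with probability tending to one.

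For $k\ge k_0$, let $\ell=\lfloor k/k_0\rfloor$. Apply the construction with $\lfloor n/\ell\rfloor$ vertices on each side, and replace each vertex by $\ell$ slightly perturbed copies. The result is $K_{k,k}$-free and has $\Omega\bigl(k^2(n/k)^{2-2/r-\varepsilon}\bigr)$ edges. If $n/k$ is bounded, a single $K_{k-1,k-1}$ already suffices. ∎
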